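\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\G}{\Gamma}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\ord}{ord}

\numberwithin{equation}{section}

\begin{document}

\title{Dimensions of arithmetic hyperbolic reflection groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that cocompact arithmetic hyperbolic reflection groups exist exactly in the dimensions $2\le n\le 8$. We also show that for $n\ge4$ the field of definition of an arithmetic reflection group has degree at most $6$.
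\end{abstract}

\maketitle

\section{Introduction}

By a reflection group we mean a discrete subgroup $\G<\Isom(\HH^n)$, $n\ge2$, which has finite covolume and is generated by reflections. Its mirrors cut $\HH^n$ into congruent Coxeter polyhedra. An arithmetic reflection group has a totally real field of definition $k$, and for $n\ge4$ it is cocompact precisely when $k\ne\QQ$. Agol, Belolipetsky, Storm and Whyte \cite{ABSW}, and independently Nikulin \cite{Nikulin07}, showed that the maximal arithmetic reflection groups fall into finitely many conjugacy classes. Their theorem does not say in which dimensions these groups occur. The main theorem of this paper answers that question: \emph{a cocompact arithmetic reflection group exists in $\HH^n$ if and only if $2\le n\le8$, and an arithmetic reflection group exists if and only if $2\le n\le19$ or $n=21$} (Theorem \ref{main}). We also prove that \emph{$[k:\QQ]\le6$ when $n\ge4$, and so $[k:\QQ]\le9$ in all dimensions} (Theorem \ref{degree} and Corollary \ref{nine}). No congruence or maximality hypothesis is made.

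Over $\QQ$ the dimensions were already known. Examples for $n\le19$ are due to Vinberg and Kaplinskaya \cite{Vinberg72,VK}, an example for $n=21$ is due to Borcherds \cite{Borcherds}, and Esselmann excluded all other $n$ \cite{Esselmann}. In the cocompact case Bugaenko found arithmetic examples in every dimension $n\le8$ \cite{Bugaenko84,Bugaenko92}, while Vinberg proved $n\le29$ \cite{Vinberg84}. Belolipetsky obtained $n\le12$ for cocompact congruence reflection groups \cite{Bel11}. The best unconditional bound we know of is $n\le15$, in a recent preprint of Kolpakov \cite{Kolpakov}. Thus what is new in the main theorem is the exclusion of the dimensions $9\le n\le15$, although our proof treats all $n\ge9$. For the degree of $k$, the previous bound in dimensions $n\ge4$ was $25$, due to Nikulin \cite{Nikulin11}. See \cite{Bel16} for a survey, and \cite{FH} for another proof of the finiteness theorem.

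The proof has two ingredients. The first replaces the eigenvalue inequality of \cite{ABSW} by the linear isoperimetric inequality in $\HH^n$. This forces the mirrors of a reflection group to have a certain density, which Siegel's formula bounds from above. For $n\ge9$ the only field other than $\QQ$ to survive is $\QQ(\sqrt5)$. Similar comparisons between the volume of the mirrors and the volume of the quotient have been used for lattices of signature $(n,2)$ by Gritsenko, Hulek and Sankaran \cite{GHS}, Ma \cite{Ma}, and Li and Wang \cite{LW}. The second ingredient is the construction, over $\QQ(\sqrt5)$, of subspaces of dimension at most $3$ which the mirrors cannot cut into compact pieces. Passing to the orthogonal complement of a root system is a technique of Borcherds, Bugaenko and Allcock \cite{Borcherds,Bugaenko92,Allcock}, and obstructing reflectivity by a symmetry of a chamber goes back to Vinberg. Here we control the complement by prescribing how the root system is glued into the lattice at a single prime.

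\section{Lattices and their roots}\label{lattices}

Let $k$ be a totally real field of degree $d$, with ring of integers $\cO$, discriminant $D_k$ and class number $h_k$. Let $(V,q)$ be a quadratic space over $k$ of dimension $N=n+1\ge5$, which has signature $(n,1)$ at the identity embedding and is positive definite at the others. We put
$$(x,y)=q(x+y)-q(x)-q(y),\qquad s_r(x)=x-\frac{(x,r)}{q(r)}\,r.$$
We write $\langle c_1,\dots,c_t\rangle$ for the form $\sum c_ix_i^2$, $J$ for the binary form $xy$, $M^t$ for the orthogonal sum of $t$ copies of $M$, and $M(c)$ for $M$ with its form multiplied by $c$. By $\disc$ we mean the Gram determinant of $(\ ,\ )$, divided by $2$ if the rank is odd. A local lattice with integral $q$ is \emph{regular} if its $\disc$ is a unit.

Let $\G$ be an arithmetic reflection group. By \cite[Lemma 7]{Vinberg67} it is commensurable with the integral orthogonal group of such a space $V$. Its reflections have the form $s_r$ with $r\in V$, and it preserves a lattice on which $q$ is integral. Let $L$ be maximal among these lattices. A \emph{root} is a vector $r\in V$ with $q(r)>0$ and $s_r\in\Or(L)$, and its \emph{mirror} is the hyperplane $r^\perp$ of $\HH^n$. The reflections in all roots generate a discrete group $W\supset\G$, so the chambers of $W$ have finite volume, and they are compact if $k\ne\QQ$.

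Fix a prime $\p$, with uniformizer $\varpi$ and norm $Q$, and set
$$L'_\p=\{x\in L_\p : q(x)\in\p,\ (x,L_\p)\subset\p\}.$$
We record three facts about the local structure of $L$.

{\bf Fact 1:} The quadratic spaces $\bar L=(L_\p/L'_\p,\,q)$ and $\bar L'=(L'_\p/\varpi L_\p,\,q/\varpi)$ over $\cO/\p$ are nondegenerate, in the sense that $q$ does not vanish on any nonzero vector in the radical of the bilinear form. For $\bar L$ this is the definition. For $\bar L'$, let $L''=\{x\in L'_\p: q(x)\in\p^2,\ (x,L'_\p)\subset\p^2\}$. Then $\varpi^{-1}L''$ is integral, $\G$-invariant and contains $L_\p$, so $L''=\varpi L_\p$ by maximality.

We put $a=a_\p=\dim\bar L$ and $b=b_\p=\dim\bar L'$, so that $a+b=N$, and call $\p$ \emph{bad} if $ab\ne0$. Replacing $(L_\p,q)$ by $(L'_\p,q/\varpi)$ exchanges $a$ and $b$ and does not change the orthogonal group. Fact 1 is the only consequence of maximality that we use.

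{\bf Fact 2:} We have $L_\p=M_0\perp M_1(\varpi)\perp B$, where $M_0$ and $M_1$ are regular of ranks $2\lfloor a/2\rfloor$ and $2\lfloor b/2\rfloor$, and $B$ is one of
$$0,\qquad \langle u\rangle,\qquad\langle\varpi u\rangle,\qquad ux^2+txy+\varpi u'y^2,$$
with $u,u'$ units and $t\in\p$. Indeed, over a finite field the bilinear radical of a nondegenerate space has dimension at most $1$, and regular subspaces of even dimension lift to orthogonal summands. If $a$ is odd we may take $M_0$ to be a sum of copies of $J$. By Hensel's lemma, every regular lattice of even rank less than $a$ embeds in $L_\p$ as an orthogonal summand.

If $a$ and $b$ are both odd, so that $B$ is binary, put $f=\ord(t^2-4\varpi uu')$ and $\kappa=Q^{(1-f)/2}$. Here $f=1$ for odd $\p$, and $f\ge2$ for dyadic $\p$. In all other cases put $\kappa=1$. Then $|\disc L_\p|^{1/2}=\kappa Q^{-b/2}$.

{\bf Fact 3:} The reflection $s_r$ preserves $L_\p$ if and only if some multiple of $r$ either lies in $L_\p$ and has unit norm, or lies in $L'_\p$ and has norm of valuation $1$. To see this take $r$ primitive, so that the condition is $(r,L_\p)\subset q(r)\cO_\p$. If $r\notin L'_\p$, this holds exactly when $q(r)$ is a unit. If $r\in L'_\p$, apply the same remark to $(L'_\p,q/\varpi)$.

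\section{The density of mirrors}\label{density}

Let $\omega_n$ be the volume of the unit $n$-sphere, and define
$$\beta_n=2^{\lfloor (n-1)/2\rfloor}\omega_n,\qquad \gamma_n=\frac{\omega_{n-1}}{(n-1)\omega_n},\qquad \rho_k(n)=\gamma_n\,\beta_n^d\,D_k^{-n/2}.$$
Let $S_k$ be the number of classes in $k^*/k^{*2}$ which are totally positive and have even valuation at every prime. Put $\lambda_\p=1+Q^{-\lfloor N/2\rfloor}$ if $\p$ is not bad, and
\begin{equation}\label{lambda}
\lambda_\p=\kappa\left(Q^{-b/2}\bigl(1+Q^{-\lfloor a/2\rfloor}\bigr)+Q^{-a/2}\bigl(1+Q^{-\lfloor b/2\rfloor}\bigr)\right)
\end{equation}
if $\p$ is bad.

\begin{theorem}\label{inequality}
For an arithmetic reflection group in dimension $n\ge4$,
$$\rho_k(n)\,S_k\prod_\p\lambda_\p\ \ge\ 1.$$
\end{theorem}

\begin{proof}
We begin with a local estimate. Give $L_\p$ and $\cO_\p$ their Haar probability measures, and let $\alpha$ be the density of the image under $q$ of the measure on $L_\p$. It is locally constant away from $0$.

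\begin{lemma}\label{alpha}
If $c$ is a unit, then $\alpha(c)\le1+Q^{-\lfloor a/2\rfloor}$, and $\alpha(c)=0$ if $a=0$.
\end{lemma}

\begin{proof}
The last claim is clear. If $a>0$ is even, the equation $q=c$ has $Q^{a-1}\pm Q^{a/2-1}$ solutions in $\bar L$, all smooth, and Hensel's lemma applies.

Let $a=2m+1$. Write $L_\p=A\perp A'$, where $A=J^m$ if $m\ge1$, and $A=J(\varpi)$ if $m=0$ (in which case $b\ge4$). The lattice $A'$ has a basis vector of unit norm; let $z$ be the corresponding coordinate. The density of $A$ at a point of valuation $s$ is
$$\phi(s)=(1-Q^{-m})\sum_{j=0}^sQ^{j(1-m)}\quad(m\ge1),\qquad\phi(s)=(Q-1)s\quad(m=0).$$
Extended piecewise linearly, $\phi$ is increasing and concave. It satisfies $\phi(0)=1-Q^{-m}$ and $\int\phi(\ord z)\,dz=1$. When the other coordinates of $A'$ are fixed, $c-q|_{A'}$ is a unit times $(z-z_1)(z-z_2)$, with $z_1,z_2$ integral over $\cO_\p$. The set where $\ord(z-z_i)\ge s$ has measure at most $Q^{-\lceil s\rceil}$, so $\int\phi(\ord(z-z_i))\,dz\le1$. By concavity $\phi(s_1+s_2)\le\phi(s_1)+\phi(s_2)-\phi(0)$. Integrating gives $\alpha(c)\le2-\phi(0)=1+Q^{-m}$.
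\end{proof}

Let $\nu(\e)$ be the number of mirrors within distance $\e$ of a point, averaged over $W\backslash\HH^n$. Let $P$ be a chamber, and $P_\e$ the set of its points at distance at least $\e$ from $\partial P$. In the upper half-space model, the map $(x,y)\mapsto(x,e^{-\e}y)$ moves each point a distance $\e$ and multiplies volume by $e^{(n-1)\e}$. It takes $P_\e$ into $P$. Hence
\begin{equation}\label{lower}
\nu(\e)\ \ge\ 1-\frac{\Vol(P_\e)}{\Vol(P)}\ \ge\ 1-e^{-(n-1)\e}.
\end{equation}

We now compute $\nu(\e)$. Let $c\in k^*$ be totally positive, and suppose that the quadric $Y_c=\{q=c\}$ has a $k$-point $r$. The group $G=\Spin(V)$ acts on $Y_c$ with stabilizer $\Spin(r^\perp)$. It is transitive on the points over $k$ and over each completion, by Witt's theorem and because $\SO(V)$ and $\SO(r^\perp)$ have the same spinor norms \cite[91:6, 101:8]{OMeara}. Both spin groups have Tamagawa number $1$. Unfolding therefore gives Siegel's formula in the form
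\begin{equation}\label{siegel}
\int_{G(k)\backslash G(\mathbb A)}\sum_{r\in Y_c(k)}\Phi(g^{-1}r)\,dg=\int_{Y_c(\mathbb A)}\Phi\,d\mu,
\end{equation}
where $dg$ and $\mu$ are the Tamagawa measures (see \cite{Weil,BR}). By the product formula we may write $\mu=D_k^{-n/2}\prod_w\mu_w$, where
$$\mu_w=|\disc V|_w^{1/2}\,|c|_w^{1-N/2}\,|dx/dq|_w .$$
Each $\mu_w$ is independent of the basis, and is unchanged when the vectors or the form are rescaled.

At a real place $\mu_w$ is $2^{\lfloor (n-1)/2\rfloor}$ times the standard volume on $\{q=1\}$. So each definite place has total mass $\beta_n$. At the identity place the vectors are $(\sinh t,\theta\cosh t)$, with $\theta$ in the unit $(n-1)$-sphere, and $|t|$ is the distance from the mirror to a base point. The set $|t|<\e$ has measure $2\beta_n(\omega_{n-1}/\omega_n)\int_0^\e\cosh^{n-1}t\,dt$. At a finite place let $\delta_\p(c)$ be the measure of the set of $r$ with $s_r\in\Or(L_\p)$. Take for $\Phi$ the indicator function of the product of all these sets. By strong approximation for $G$, the left side of \eqref{siegel} is then twice the average number of mirrors within distance $\e$ whose roots have norm in $ck^{*2}$. Summing over the square classes $c$, we get
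$$\nu(\e)\le(n-1)\,\rho_k(n)\int_0^\e\cosh^{n-1}t\,dt\ \sum_c\prod_\p\delta_\p(c).$$

If $\ord_\p c$ is even, we rescale so that $c$ is a unit. Fact 3 and Lemma \ref{alpha} give
$$\delta_\p(c)=|\disc L_\p|^{1/2}\alpha(c)\le\kappa Q^{-b/2}\bigl(1+Q^{-\lfloor a/2\rfloor}\bigr),$$
and $\delta_\p(c)=0$ if $a=0$. If $\ord_\p c$ is odd, the same holds with $a$ and $b$ exchanged. At most $S_k$ classes $c$ have given parities at all primes, so $\sum_c\prod_\p\delta_\p(c)\le S_k\prod_\p\lambda_\p$. Compare with \eqref{lower} and let $\e\to0$.
\end{proof}

{\bf Remark:} As a check on the normalization, the same measures applied to the definite root lattice $H_4$ over $k=\QQ(\sqrt5)$ give $\beta_3^2\,5^{-3/2}/\zeta_k(2)=120$ roots.

\section{Fields of definition}\label{fields}

We use the following results on totally real fields.

(A) $S_k$ is the order of the $2$-torsion subgroup of the narrow class group, and $S_k\le2^{\lfloor d/2\rfloor}h_k$ by the theorem of Armitage and Fr\"ohlich (see \cite[\S4]{Lemmermeyer}, \cite[Thm.~3.12]{DV}).

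(B) $h_k\le(\pi^2/6)^d(d!/d^d)^2D_k$. Indeed, each class contains an ideal of norm at most $M=(d!/d^d)D_k^{1/2}$, and there are at most $M^2\zeta_k(2)$ such ideals.

(C) $D_k>50^de^{-70}$, a weak form of Odlyzko's bound \cite{Odlyzko}.

(D) If $D_k^{1/d}\le14$, then $d\le9$. For $d=2,\dots,9$ the least discriminants are $5$, $49$, $725$, $14641$, $300125$, $20134393$, $282300416$ and $9685993193$ \cite{Voight}. In particular $D_k^{1/d}\ge\sqrt5$ for $d\ge2$, and $D_k^{1/d}>6.8$ for $d\ge5$.

At a bad prime, \eqref{lambda} gives $\lambda_\p<1$ if $Q\ge3$ or $N\ge10$, and $\lambda_\p<1.39$ in any case (treat $\min(a,b)=1$ and $\min(a,b)\ge2$ separately). Since $\prod_p(1+p^{-2})=15/\pi^2$ and $\zeta(5)<1.037$, it follows that
\begin{equation}\label{products}
\prod_\p\lambda_\p<1.7^d\quad(n\ge4),\qquad \prod_{\p\text{ not bad}}\lambda_\p<1.037^d\quad(n\ge9).
\end{equation}
We also have
\begin{equation}\label{step}
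\frac{\rho_k(n+2)}{\rho_k(n)}=\frac{n-1}{n}\left(\frac{4\pi}{n+1}\right)^dD_k^{-1}.
\end{equation}

\begin{theorem}\label{degree}
The field of definition of an arithmetic reflection group in dimension $n\ge4$ has degree at most $6$.
\end{theorem}

\begin{proof}
Suppose that $d\ge7$. We have $\gamma_5<\gamma_4=1/4$, $\beta_4=16\pi^2/3$ and $\beta_5/\beta_4=3\pi/4$. So $\rho_k(n)\le\rho_k(4)$ by (D) and \eqref{step}. Theorem \ref{inequality}, \eqref{products} and (A) give
\begin{equation}\label{four}
D_k^2\le\tfrac14\,(89.5)^d\,2^{\lfloor d/2\rfloor}h_k.
\end{equation}
By (B), $D_k\le\frac14(208.3)^d(d!/d^d)^2$, and for $d\ge7$ this implies $D_k^{1/d}<40$. The Hilbert class field of $k$ is totally real, of degree $dh_k$, with the same root discriminant. By (C) we get $dh_k\le313$, so $h_k\le44$. Now \eqref{four} gives $D_k^{1/d}<13.4$. Applying (D) to the Hilbert class field shows that $d\le9$ and $h_k=1$. For $d=7,8,9$, inequality \eqref{four} then gives $D_k<10^7$, $1.3\cdot10^8$ and $1.3\cdot10^9$ respectively. This contradicts (D).
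\end{proof}

The degree is at most $7$ for $n=2$ \cite{Linowitz}, and at most $9$ for $n=3$ \cite{BL}. So we obtain:

\begin{cor}\label{nine}
The field of definition of any arithmetic hyperbolic reflection group has degree at most $9$.
\end{cor}

{\bf Remark:} This also gives an effective proof of the finiteness theorem of \cite{ABSW} in each dimension $n\ge4$, with no use of spectral gaps. Once $d\le6$, Theorem \ref{inequality} with (A) and (B) bounds $D_k$. It bounds the norms of the bad primes as well, because $\lambda_\p=O(Q^{-1/2})$ for these. After rescaling, $L$ has bounded discriminant, and so lies in one of finitely many classes. A maximal reflection group is equal to the group $W$ of its lattice.

In high dimensions much more is true. We first isolate a prime which must be bad.

\begin{lemma}\label{ramified}
If $d=2$ and $n=9$, there is a prime $\q_0$ at which $a$ and $b$ are odd, and which is dyadic or has norm $\equiv3\pmod4$. If $k=\QQ(\sqrt2)$ and $\q_0$ is dyadic, then $f\ge3$ at $\q_0$.
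\end{lemma}

\begin{proof}
The element $\delta=-\disc V$ is negative at exactly one real place. By Hilbert reciprocity, $(-1,\delta)_{\q_0}=-1$ for some prime $\q_0$. The summands $M_0$ and $M_1(\varpi)$ of Fact 2 contribute unramified classes to $\delta$. So $B$ is binary, and $-1$ is not a norm from the extension of $k_{\q_0}$ generated by $\sqrt{t^2-4\varpi uu'}$. This gives the first claim. That extension is defined by an Eisenstein polynomial, so its discriminant and its conductor are $\q_0^f$. At the dyadic prime of $\QQ(\sqrt2)$ we have $-1\in1+\q_0^2$, and hence $f\ge3$.
\end{proof}

\begin{theorem}\label{golden}
An arithmetic reflection group with $n\ge9$ and $k\ne\QQ$ has $k=\QQ(\sqrt5)$.
\end{theorem}

\begin{proof}
We have $\gamma_{10}<0.1368$, $0.1455<\gamma_9<0.1456$, $\beta_{10}<331.7$ and $408<\beta_9<408.03$. With \eqref{step} and (D), this gives $\rho_k(n)\le0.3\,\rho_k(9)$ for $n\ge10$. So for all $n\ge9$ we get
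\begin{equation}\label{high}
D_k^{9/2}\le0.1456\,(423.2)^d\,2^{\lfloor d/2\rfloor}h_k .
\end{equation}
Inserting (B) gives $D_k<20$ for $d=2$, $D_k<82$ for $d=3$, $D_k<400$ for $d=4$, and $D_k^{1/d}<5$ for $d\ge5$. Hence $D_k\in\{5,8,12,13,17,49,81\}$. These fields have class number $1$, and then \eqref{high} leaves only $D_k=5$ and $D_k=8$.

Let $k=\QQ(\sqrt2)$. Then $S_k=1$ and $\rho_k(9)<2.1$. The primes which are not bad contribute less than $1.076$, which excludes $n\ge10$. If $n=9$, the prime $\q_0$ either has $Q\ge7$, or has $Q=2$ and $\kappa\le1/2$. In both cases $\lambda_{\q_0}<0.42$. Since $2.1\cdot1.076\cdot0.42<1$, this contradicts Theorem \ref{inequality}.
\end{proof}

\section{Sections of the mirror arrangement}\label{sections}

From now on $k=\QQ(\sqrt5)$, $\tau=(1+\sqrt5)/2$, $\sigma$ is the nontrivial automorphism of $k$, and $n\ge9$. The smallest norms of primes are $4$, $5$, $9$ and $11$. The narrow class number is $1$. So by scaling $q$ and passing to $L'_\q$ at suitable primes, we may assume that $a_\q\ge b_\q$ for every $\q$. We scale each root $r$ so that $q(r)$ is a squarefree element of $\cO$. By Fact 3, $r$ then lies in $L$, and in $L'_\q$ whenever $\q\mid q(r)$.

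\begin{lemma}\label{badprimes}
\begin{enumerate}
\item If $n=9$, then $b_\q\le3$ for every $\q$, and $b_{(\sqrt5)}\le2$.
\item If $n=10$, then $b_\q\le2$ for every $\q$. If $(3)$ is bad, it is the only bad prime.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $S_k=1$, $\rho_k(9)<17.34$ and $\rho_k(10)<4.82$. By Theorem \ref{inequality} and \eqref{products}, the product of $\lambda_\q$ over any set of bad primes exceeds $0.053$ if $n=9$, and $0.19$ if $n=10$.

Let $n=9$. The prime $\q_0$ of Lemma \ref{ramified} is $(2)$ or has $Q\ge11$. So $\lambda_{\q_0}<0.302$, and $\lambda_{\q_0}<0.04$ if $b_{\q_0}=5$. Any other prime with $b\ge4$, or $(\sqrt5)$ with $b=3$, has $\lambda_\q<0.095$. As $0.302\cdot0.095<0.053$, this proves (1).

Let $n=10$. A prime with $b\ge3$ has $\lambda_\q<0.131$. Every bad prime has $\lambda_\q<0.503$, and $\lambda_{(3)}<0.334$ if $(3)$ is bad. As $0.503\cdot0.334<0.19$, this proves (2).
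\end{proof}

We will use two standard theorems on a space $V'$ of dimension at least $3$ which is indefinite at the identity and definite at $\sigma$. Every element of $k^*$ which is positive at $\sigma$ is a spinor norm of $\SO(V')$ \cite[101:8]{OMeara}. The kernel of the spinor norm on $\SO(V')$ is dense in the restricted product of the local kernels over the finite primes (strong approximation, \cite[104:4]{OMeara}). Note also that the rotations of a regular binary lattice, or of a rescaling of one, have all units as spinor norms.

\begin{lemma}\label{global}
Let $R$ be a totally positive definite lattice of rank less than $n$, with isometric embeddings $\varphi_\q:R_\q\to L_\q$ for all $\q$. Then there is an embedding $\varphi:R\to L$ with $\varphi\in\Or(L_\q)\varphi_\q$ for all $\q$.
\end{lemma}

\begin{proof}
By Hasse--Minkowski there is an embedding $\varphi_0:kR\to V$. By Witt's theorem $\varphi_\q=g_\q\varphi_0$ with $g_\q\in\Or(V_\q)$, and we can take $g_\q\in\Or(L_\q)$ for almost all $\q$. The lattice with localizations $g_\q^{-1}L_\q$ is in the genus of $L$. This genus has one class, since all local units are spinor norms and the narrow class number is $1$ \cite[102:7, 104:5]{OMeara}. So that lattice is $g^{-1}L$ for some $g\in\Or(V)$, and we take $\varphi=g\varphi_0$.
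\end{proof}

Let $H_2$ and $A_2$ be the lattices with forms $x^2-\tau xy+y^2$ and $x^2-xy+y^2$. Let $(X,\p,\varpi)$ be one of the triples
$$(H_2,\ (\sqrt5),\ 3-\tau),\qquad(A_2,\ (3),\ 3).$$
The residue field $F=\cO/\p$ is $\FF_5$ or $\FF_9$, and $-1$ is a square in it. The lattice $X$ is regular away from $\p$, and $X_\p=\langle1,\varpi\rangle$. Consider
$$R=X(c_1)\perp\dots\perp X(c_t),$$
with $c_i$ totally positive, squarefree and prime to $\p$. Let $e_i,w_i$ be an orthogonal basis of the $i$th summand at $\p$, with $q(e_i)=c_i$ and $q(w_i)=\varpi c_i$. We give $F^t$ the form $\sum c_ix_i^2$.

\begin{lemma}\label{glue}
Let $C\subset F^t$ be a nondegenerate subspace (possibly $0$) or an isotropic line. Put $C_1=C$ in the first case and $C_1=0$ in the second. Suppose that
$$\bar L\cong\langle c_1,\dots,c_t\rangle\perp J^{\,t-\dim C}\perp Z_0,\qquad\bar L'\cong C_1\perp Z_1$$
at $\p$. Then $R_\p$ embeds in $L_\p$ in such a way that the following hold.
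\begin{enumerate}
\item $\sum x_iw_i\in L'_\p$ if and only if $(x_1,\dots,x_t)\bmod\p$ lies in $C$.
\item The orthogonal complement of $R_\p$ is $\tilde Z_0\perp\tilde Z_1(\varpi)\perp E(-\varpi)$, where $\tilde Z_0,\tilde Z_1,E$ are regular lattices lifting $Z_0$, $Z_1$ and $C^\perp/(C\cap C^\perp)$. It meets $L'_\p$ in $\varpi\tilde Z_0\oplus\tilde Z_1\oplus\varpi E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lift the two decompositions to
$$L_\p=\langle c_1,\dots,c_t\rangle\perp J^{\,t-\dim C}\perp\tilde Z_0\perp\tilde C_1(\varpi)\perp\tilde Z_1(\varpi),$$
and send the $e_i$ to the basis of the first summand. In the first case the $w_i$ span a lattice $(\tilde C_1\perp E)(\varpi)$. In the second they span $(J\perp E)(\varpi)$, where the first basis vector of $J$ reduces into $C$. Diagonalize $E$, and send the generator of each summand $\langle\varpi u\rangle$ of $E(\varpi)$ to the vector $(1,\varpi u)$ in its own copy of $J$. The complement there is spanned by $(1,-\varpi u)$. Map $\tilde C_1(\varpi)$ identically, and in the second case map $J(\varpi)$ to the remaining copy of $J$ by $(x,y)\mapsto(\varpi x,y)$. Both claims can now be read off.
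\end{proof}

We will apply Lemmas \ref{global} and \ref{glue} together, to get a sublattice $R\subset L$ whose standard roots (ten in each $H_2$, six in each $A_2$) are roots of $L$. We then say that $R$ is \emph{glued along $C$}. If all $c_i=1$ and $a_\q>2t$ for $\q\ne\p$, Fact 2 provides the embeddings away from $\p$.

For such an $R$ put $K=L\cap R^\perp$, and let $\Pi\cong\HH^{n-2t}$ be the subspace of $\HH^n$ defined by $K$. A \emph{wall} is a hyperplane of $\Pi$ cut out by a mirror. The walls divide $\Pi$ into \emph{cells}. Each cell lies in a chamber of $W$, and is therefore compact. A root in $K$ will be called an \emph{orthogonal root}; it always gives a wall. For vectors $r,r'$ put
$$y(r,r')=\frac{(r,r')^2}{q(r)q(r')}.$$
For two hyperplanes this is $4\cos^2$ of their angle, or $4\cosh^2$ of their distance. It lies in $\cO$ if both reflections preserve a lattice.

Call an orthogonal root $r$ \emph{even} or \emph{odd} according to the parity of $\ord_\p q(r)$. By Lemma \ref{glue}(2) it has an anisotropic image $\bar r$, in $Z_0$ if it is even and in $Z_1$ if it is odd. For roots of the same parity,
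\begin{equation}\label{congruence}
y(r,r')\equiv y(\bar r,\bar r')\pmod\p .
\end{equation}
In particular $y(r,r')\equiv4$ if $\bar r$ and $\bar r'$ are proportional. The possible dihedral angles $\pi/m$ over $k$ have $m=2,3,4,5,6,10$, with $y=0,1,2,\tau^2,3,\tau+2$. Modulo $\sqrt5$ these are $0,1,2,4,3,0$. So for $X=H_2$, two simple roots of a finite root system with $y\equiv4$ generate a system of type $H_2$.

\begin{lemma}\label{walls}
Let $X=H_2$, and let $R$ be glued along $C$.
\begin{enumerate}
\item Let $\Psi$ be an irreducible component of the finite system of roots whose mirrors pass through a given point of $\Pi$. If $\Psi\not\subset kR$, then either $\Psi$ is orthogonal to $R$, or it has type $H_3$ or $H_4$, contains one summand of $R$, and is orthogonal to the others. So each wall comes from an orthogonal root, or from a system $H_3$ containing the $i$th summand for some $i$. In the second case we call it an \emph{$i$-wall}.
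\item The reflection of $\Pi$ in any wall is induced by an element of $\Or(K)$.
\item If some vector of $C$ has nonzero $i$th coordinate, there are no $i$-walls.
\item If $c_i=1$, any two $i$-walls have $y\equiv4\pmod\p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each summand of $R$ lies in one component, and the only irreducible systems of rank at least $3$ containing $H_2$ are $H_3$ and $H_4$. This gives (1). For an $i$-wall, the Weyl group of $H_3$ contains the map which is $-1$ on the span of $H_3$. It preserves $kR$ and induces the required reflection, which gives (2).

The root lattice $H_3$ has $\disc$ prime to $\p$. So it contains a vector $x$ with $(x,w_i)$ a unit at $\p$, while $(x,w_j)=0$ for $j\ne i$. If $\sum x_jw_j\in L'_\p$, pairing with $x$ shows that $x_i\in\p$. This gives (3).

For (4), fix simple roots $r_1,r_2$ of the $i$th summand. The group generated by $-1$ and the Weyl group of $H_2$ is transitive on ordered pairs of simple roots. So every $i$-wall is cut out by a root $x$ of norm $1$ with $(x,r_1)=0$ and $(x,r_2)=-1$. The projection of $x$ to $kR$ is independent of the wall and has norm $1/\varpi$. If $p,p'$ are the projections to $kK$ of two such roots $x,x'$, then $q(p)=q(p')=1-1/\varpi$, and
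$$\frac{(p,p')}{q(p)}=\frac{\varpi(x,x')-2}{\varpi-1}\equiv2\pmod\p.\qedhere$$
\end{proof}

The last tool concerns right-angled pentagons.

\begin{lemma}\label{pentagon}
Let $\ell_1,\dots,\ell_5$ be the lengths of the consecutive sides of a right-angled hyperbolic pentagon, and put $x_j=4\sinh^2\ell_j$. Suppose that $x_j\in\cO$ and $-4<x_j^\sigma<0$ for all $j$. Then $x_2$ and $x_3$ are not both divisible by $\sqrt5$.
\end{lemma}

\begin{proof}
First note that a totally positive $u\in\cO$ with $u>1$ and $u^\sigma<3$ is either $2$ or at least $\tau^2$. Indeed $u-u^\sigma=j\sqrt5$ with $j\in\ZZ$, and $j\ge0$. If $j=0$ then $u=2$; if $j=1$ then $u\in\tau+\ZZ$ and $u^\sigma>0$; and if $j\ge2$ then $u>4$. In particular $u\ge\tau^2$ whenever $u$ is totally positive and $u^\sigma<1$.

Put $y_j=x_j+4$. With indices modulo $5$, we have $\sinh\ell_j\sinh\ell_{j+1}=\cosh\ell_{j+3}$ \cite[Thm.~2.3.4]{Buser}, that is, $x_jx_{j+1}=4y_{j+3}$. Suppose that $\sqrt5$ divides $x_2$ and $x_3$. Then $5\mid y_5$ and $\sqrt5\mid y_4$. The prime $2$ divides $x_2x_3$, and by symmetry we may assume $2\mid x_3$. Applying the first paragraph to $x_3/2\sqrt5$, $y_5/5$ and $y_4/\sqrt5\tau$ gives
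$$x_3\ge2\sqrt5\tau^2,\qquad x_5\ge5\tau^2-4>9,\qquad x_4\ge2\sqrt5\tau-4>3.2 .$$
Then $x_2=x_4x_5/4-4>3.2$. So $u=x_2/\sqrt5$ has $u>1$ and $u^\sigma<2$, whence $x_2\ge\sqrt5\tau^2$. But now
$$x_4=\frac{4y_2}{x_5}=\frac{16(x_2+4)}{x_2x_3-16}\le\frac{16(\sqrt5\tau^2+4)}{10\tau^4-16}<3.1,$$
a contradiction.
\end{proof}

\section{Dimensions of arithmetic hyperbolic reflection groups}

We can now prove the main theorem.

\begin{theorem}\label{main}
A cocompact arithmetic reflection group exists in $\Isom(\HH^n)$ if and only if $2\le n\le8$. An arithmetic reflection group exists in $\Isom(\HH^n)$ if and only if $2\le n\le19$ or $n=21$.
\end{theorem}

\begin{proof}
The examples are those of \cite{Bugaenko84,Bugaenko92,Vinberg72,VK,Borcherds}. Groups with $k=\QQ$ and $n\ge4$ are not cocompact, and they have $n\le19$ or $n=21$ by \cite{Esselmann}. By Theorem \ref{golden}, it remains to show that there is no arithmetic reflection group with $k=\QQ(\sqrt5)$ and $n\ge9$. Suppose there is one, and choose it with $n$ minimal. We keep the notation of Section \ref{sections}.

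If $n\ge11$, then $a_\q\ge6$ for all $\q$, and we can glue $R=H_2$ along $C=0$. By Lemma \ref{walls}(2), the mirrors of $\Or(K)$ cut $\Pi$ into compact pieces. They therefore define an arithmetic reflection group over $k$ in dimension $n-2$, contrary to minimality. So $n=9$ or $n=10$.

\medskip
{\bf Dimension 9.} Take $X=H_2$ and $R=H_2^3$, so that $\Pi\cong\HH^3$. By Lemma \ref{badprimes}, $a_\q\ge7$ for all $\q$, and $b\le2$ at $\p=(\sqrt5)$. A nondegenerate space over $\FF_5$ is determined by its dimension and by the square class $\det$ of the product of its diagonal coefficients; note that $\det J=1$. The vectors $(1,1,2)$ and $(1,1,1)$ have norms $1$ and $3$, which represent both square classes. Letting $v$ denote one of these two vectors, we can glue $R$ as follows.
$$
\begin{array}{c|c|c|c|c}
\text{Case}&(a,b)\text{ at }\p&C&Z_0&Z_1\\ \hline
\text{I}&(10,0)&0&\text{a line}&0\\
\text{II}&(9,1),\ \det\bar L\text{ a square}&0&0&\text{a line}\\
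\text{III}&(9,1),\ \det\bar L\text{ a nonsquare}&Fv&\text{an anisotropic plane}&0\\
\text{IV}&(8,2)&Fv&\text{a line}&\text{a line}
\end{array}
$$
In Case III we choose $v$ so that $Fv\cong\bar L'$. In Case IV we choose it so that $Z_1\cong Z_0$.

\begin{lemma}\label{fourth}
In Cases {\rm I}, {\rm II} and {\rm IV} there is no system of orthogonal roots of type $H_2$.
\end{lemma}

\begin{proof}
Suppose that such a system spans a lattice $H_2(c)\subset K$.

In Case II its roots are odd, so at $\p$ it lies in $L'_\p$ and contains a vector $w$ with $\ord_\p q(w)=2$. The image of $w$ in the line $\bar L'$ is isotropic, hence zero. So $w/\varpi\in K_\p$ has unit norm, which contradicts $Z_0=0$.

In Cases I and IV write $c=c_4$ or $c=\varpi c_4$, with $c_4$ prime to $\p$. Then $Z_0\cong\langle c_4\rangle$, and in Case IV also $Z_1\cong\langle c_4\rangle$. Identify $H_2$ with $\ZZ[\zeta_5]$. Multiplication by $1-\zeta_5$ scales the form by $\varpi$, so $H_2(\varpi)_\q\cong(H_2)_\q$ for $\q\ne\p$. Thus, at each $\q\ne\p$, the lattice $R^+=H_2^3\perp H_2(c_4)$ embeds in $L_\q$, with its last summand in $L'_\q$ if $\q\mid c_4$. By Fact 3, the reflections in its standard roots preserve $L_\q$.

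We glue $R^+$ afresh at $\p$, along a subspace $C^+\subset F^4$. In Case I let $C^+$ be the isotropic line spanned by $(1,1,2,x)$ with $c_4x^2=4$, or by $(1,1,1,x)$ with $c_4x^2=2$. Exactly one of these exists. In Case IV let $C^+$ be spanned by $(v,0)$ and $(0,0,0,1)$. In both cases Lemma \ref{glue} applies to $R^+$ with both residual spaces $Z_0,Z_1$ equal to zero. So $R^+$ has no orthogonal roots, and by Lemma \ref{walls}(3) it has no $i$-walls. Its subspace $\Pi$ is then a complete geodesic without walls, which contradicts the compactness of the cells.
\end{proof}

\emph{Case IV.} There are no $i$-walls, by Lemma \ref{walls}(3). So a vertex of a cell gives a rank $3$ system of orthogonal roots. Two of its simple roots have the same parity. By \eqref{congruence} they have $y\equiv4$, and so generate a system $H_2$. This contradicts Lemma \ref{fourth}.

\emph{Cases I and II.} Colour the $i$-walls with the colour $i\in\{1,2,3\}$, and the walls of orthogonal roots with a fourth colour. By Lemma \ref{walls}(4) and \eqref{congruence}, two walls of the same colour have $y\equiv4$.

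We claim that the cells are right-angled. Consider the components not contained in $kR$ at a general point of an edge. If there are two, the angle is right. Otherwise there is one, which by Lemma \ref{walls}(1) is $H_4$ or an irreducible rank $2$ system of orthogonal roots. In $H_4$, the complement of a subsystem $H_2$ is another $H_2$. A rank $2$ system of orthogonal roots has $y\equiv4$, so it is $H_2$. Both possibilities are excluded by Lemma \ref{fourth}, which proves the claim.

Adjacent faces of a cell have $y=0$, and hence have different colours. A compact right-angled polyhedron in $\HH^3$ has a pentagonal face, by Euler's formula. The five walls around it use three colours, so after a cyclic relabelling the first and third have the same colour, and so do the second and fourth. The side lying in the $j$th wall is the common perpendicular of the two neighbouring walls. So $4\cosh^2\ell_j$ is their invariant $y$. It lies in $\cO$ by Lemma \ref{walls}(2), and its conjugate lies in $(0,4)$ because $q^\sigma$ is definite. Moreover $4\sinh^2\ell_2$ and $4\sinh^2\ell_3$ lie in $\p$. This contradicts Lemma \ref{pentagon}.

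\emph{Case III.} Again there are no $i$-walls, and all orthogonal roots are even. To such a root $r$ attach its \emph{frame}, the unordered pair of lines $\{F\bar r,\bar r^\perp\}$ in $Z_0$. At a vertex of a cell, the images of the three simple roots are linearly dependent, so their Gram determinant lies in $\p$. This excludes $A_3$, $B_3$ and $H_3$. Thus one root is orthogonal to the other two, and those two have $y\equiv4$. Since $Z_0$ is anisotropic, those two have proportional images. So the three roots have the same frame.

The boundary of a cell is connected, so all its walls have the same frame. The reflections in these walls preserve the frame, and they generate a group which carries these walls to all the others. Hence all orthogonal roots have the same frame.

On the other hand, $\tilde Z_0\cong\langle1,3\rangle$ has a rotation of order $3$. Extend it by the identity to the rest of $L_\p$. It is a square, so its spinor norm is trivial. By strong approximation in $kK$, some element of $\Or(L)$ fixes $R$ pointwise and induces this rotation on $Z_0$. It permutes the orthogonal roots, and so preserves their frame. But the rotation permutes the six lines of $Z_0$ in two orbits of length $3$. This contradiction excludes $n=9$.

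\medskip
{\bf Dimension 10.} If $(3)$ is not bad, take $X=A_2$ and $\p=(3)$. Otherwise take $X=H_2$ and $\p=(\sqrt5)$. By Lemma \ref{badprimes}, $\p$ is not bad in either case, and $a_\q\ge9$ for all $\q$. Let $\zeta\in\cO_\p$ be a root of unity of order $Q-1\in\{8,4\}$. Glue $R=X^4$ along the isotropic line $C$ spanned by $(1,\zeta,\zeta^2,\zeta^3)$. Then $\Pi\cong\HH^2$ and
$$K_\p\cong\langle u\rangle\perp J(\varpi),\qquad u\text{ a unit}.$$
For $\q\ne\p$, the lattice $K_\q$ is an orthogonal summand of $L_\q$ of rank $3$. By Fact 2 it has a summand which is a regular binary lattice up to scaling.

\begin{lemma}\label{onlyorthogonal}
Every wall comes from an orthogonal root.
\end{lemma}

\begin{proof}
For $X=H_2$ this is Lemma \ref{walls}(3). Let $X=A_2$. The roots whose mirrors contain a given wall form a system of rank $9$. Exactly one of its components, say $\Psi$, is not contained in $kR$. If $\Psi$ contains $j$ summands of $R$, it has rank $2j+1$ and is orthogonal to the other summands. We must show that $j=0$. By the classification of finite root systems, the other possibilities are $A_3$, $B_3$ and $H_3$ with $j=1$, $A_5$ with $j=2$, and $E_7$ with $j=3$.

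If $j=1$, the summand lies in a root lattice $A_3$ or $H_3$, which is regular at $3$. This is excluded exactly as in Lemma \ref{walls}(3). If $j=2$, some root of $A_5$ has inner product $\equiv\pm1\pmod3$ with each of the two vectors $w_i,w_{i'}$ in question. Pairing it with $\sum_l\zeta^{l-1}w_l\in L'_\p$ gives $\zeta^{i-i'}\equiv\pm1$, which is false. If $j=3$, then $E_7$ is regular at $3$. Modulo $3$, the three vectors $w_i$ span a totally isotropic subspace of the $4$-dimensional complement of the three $e_i$. So they are linearly dependent, and $C$ contains a nonzero vector with a zero coordinate, which is also false.
\end{proof}

It follows that the walls are the mirrors of those reflections in $\Or(K)$ whose roots have norm of even valuation at $\p$. So $\Or(K)$ permutes the walls. The group $W_K$ generated by these reflections is transitive on the cells. It acts trivially on $\Delta=K_\p^\#/K_\p\cong F^2$, where $K_\p^\#$ is the dual lattice.

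The rotation $g_\p=1\perp\operatorname{diag}(\zeta,\zeta^{-1})$ of $K_\p$ has spinor norm $\zeta$. The unit $-\tau$ is positive at $\sigma$ and is a nonsquare at $\p$, so it has the same square class there as $\zeta$. It is the spinor norm of an element of $\SO(kK)$, and of an element of $\SO(K_\q)$ for every $\q\ne\p$. By strong approximation there is $g\in\SO(K)$ which acts on $\Delta$ as $g_\p$ does. Both $g$ and $-g$ have order $Q-1$ on $\Delta$, and one of them preserves $\Pi$. Multiplying it by an element of $W_K$, we get an element of $\Or(K)$ which stabilizes a cell. The cell is compact, so this element has finite order, and the order is divisible by $Q-1$. Hence $\Or(K)$ contains an element $g_1$ of order $Q-1$.

If $\p=(3)$, the eigenvalues of $g_1$ are $\pm1,\xi,\xi^{-1}$ with $\xi$ of order $8$. Taking the trace gives $\sqrt2\in k$, which is false.

So $\p=(\sqrt5)$, and by Lemma \ref{badprimes} the only bad prime is $(3)$. Now $g_1$ has order $4$, and the kernel of $g_1^2+1$ is a plane $\langle c,c\rangle$ in $kK$. This plane is hyperbolic at $(3)$. So is the space $kR$, since $R$ is regular at $(3)$ with square discriminant and rank $8$. Thus $V$ has Witt index $5$ at $(3)$. The same holds at every other prime, because $L$ is regular there. Therefore the even Clifford algebra of $V$ splits at all finite places. It also splits at the place of signature $(10,1)$, but not at the place of signature $(11,0)$. This contradicts Hilbert reciprocity, and excludes $n=10$.
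\end{proof}

\section{Conclusion}

The range of dimensions in Theorem \ref{main} is exact, but we do not claim that the bound $6$ in Theorem \ref{degree} is attained. The proof treats every small prime in the least favourable way, and an examination of individual fields may lower it. The general bound $9$ in Corollary \ref{nine} now comes from dimension $3$ alone, where we have not improved on \cite{BL}.

Theorem \ref{main} reduces the classification of maximal arithmetic reflection groups with $k\ne\QQ$ to the dimensions $n\le8$. For $4\le n\le8$, Theorem \ref{inequality} gives an explicit finite set of candidate lattices. It would be interesting to go through this set, starting with $n=8$, and to learn whether Bugaenko's commensurability class is the only one there.

Finally, arithmeticity is essential to both halves of our argument. For arbitrary compact Coxeter polyhedra the best bound we know of is $n\le17$ \cite{Kolpakov}. By Theorem \ref{main}, a compact Coxeter polyhedron of dimension $9$ or more would have to be nonarithmetic. Does one exist?

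\end{document}
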